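\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{microtype}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand\CC{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\cO{\mathcal O}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cQ{\mathcal Q}
\newcommand\fg{\mathfrak g}
\newcommand\fh{\mathfrak h}
\newcommand\fk{\mathfrak k}
\newcommand\fgl{\mathfrak{gl}}
\newcommand\fsl{\mathfrak{sl}}
\newcommand\fsp{\mathfrak{sp}}
\newcommand\GL{\operatorname{GL}}
\newcommand\SL{\operatorname{SL}}
\newcommand\SO{\operatorname{SO}}
\newcommand\Symp{\operatorname{Sp}}
\newcommand\ad{\operatorname{ad}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\defi[1]{\emph{#1}}

\title{Excluded holonomy groups for log Calabi--Yau pairs}
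\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a log smooth Calabi--Yau pair with nonempty boundary and stable
logarithmic tangent bundle is either irreducible Calabi--Yau or irreducible
holomorphic symplectic. This was previously known in dimension at most~$9$. The
result extends, up to a cyclic cover, to log canonical pairs with strongly stable
logarithmic tangent sheaf. Both statements follow from a logarithmic analogue of
Berger's classification of holonomy groups, whose proof uses mixed Hodge theory
in place of a Ricci-flat metric.
\end{abstract}

\maketitle

Apart from tori, the factors in the Beauville--Bogomolov decomposition come in two
kinds, Calabi--Yau and holomorphic symplectic~\cite{beauville}. The reason that
there is no third kind is differential geometric: Yau's theorem provides a
Ricci-flat metric, and Berger's list restricts its holonomy. In this paper, we prove
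the same dichotomy for pairs $(X,D)$ with $K_X+D\sim 0$, where a suitable metric is
not available.

Let $X$ be a compact K\"ahler manifold of dimension $n\geq 2$, and let $D\neq 0$
be a reduced simple normal crossing divisor with $K_X+D\sim 0$. Following
Guenancia~\cite[Def.~1.1]{guenancia}, the pair is \defi{irreducible Calabi--Yau},
or \defi{ICY}, if $H^0(X,\Omega_X^p(\log D))=0$ for $0<p<n$. It is
\defi{irreducible holomorphic symplectic}, or \defi{IHS}, if the algebra
$\bigoplus_p H^0(X,\Omega^p_X(\log D))$ is generated by a symplectic form.
Guenancia showed that $T_X(-\log D)$ is slope stable for both kinds of pairs. He
proved the converse for $n\leq 9$, by a computer-assisted analysis of the possible
holonomy representations~\cite[Thm.~C]{guenancia}, which left open whether
exotic pairs exist in higher dimensions. We show that they do not.

\begin{thm}\label{thm:main}
Let $X$ be a compact K\"ahler manifold of any dimension $n\geq 2$, and let
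$D\neq 0$ be a reduced simple normal crossing divisor with $K_X+D\sim 0$. If
$T_X(-\log D)$ is stable with respect to some K\"ahler class, then $(X,D)$ is ICY
or IHS.
\end{thm}

Thus, stability characterizes the irreducible pairs. Our argument also allows
singularities, for which the definitions have to take covers into account.

\begin{defn}\label{def:pairs}
A \defi{Calabi--Yau pair} is a log canonical pair $(X,D)$, where $X$ is a normal
complex projective variety of dimension $n\geq 2$, the divisor $D$ is reduced and
possibly zero, and $K_X+D\sim 0$. A \defi{quasi-\'etale cover} of it is a pair
$(X',f^{-1}(D))$, where $X'$ is a normal variety and $f\colon X'\to X$ is finite,
surjective, and \'etale in codimension~$1$. It is again a Calabi--Yau pair.
\begin{enumerate}
\item The pair is \defi{ICY}, respectively \defi{IHS}, if the reflexive
logarithmic forms on each of its quasi-\'etale covers satisfy the corresponding
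condition above~\cite[Def.~2.2]{guenancia}.
\item The sheaf $T_X(-\log D)$ is \defi{strongly stable} with respect to an ample
class if the logarithmic tangent sheaf of each quasi-\'etale cover is stable with
respect to the pullback of that class.
\item The pair has \defi{vanishing augmented irregularity} if none of its
quasi-\'etale covers has a nonzero reflexive logarithmic $1$-form.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:singular}
Let $(X,D)$ be a Calabi--Yau pair such that $T_X(-\log D)$ is strongly stable.
Then either $(X,D)$ is ICY, or $n$ is even and $(X,D)$ has a cyclic quasi-\'etale
cover, of degree dividing $n/2$, which is IHS.
\end{thm}

Both theorems come from a computation of the algebraic holonomy group of Balaji and
Koll\'ar~\cite{balaji-kollar}. For a polystable sheaf of slope zero, this is the
group of automorphisms of a general fiber which fix all global tensors.

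\begin{thm}\label{thm:holonomy}
Let $(X,D)$ be a Calabi--Yau pair with vanishing augmented irregularity, such that
$T_X(-\log D)$ is polystable with respect to an ample class. Let
$G\subset\GL(V)$ be its algebraic holonomy group. Then there is a decomposition
$V=V_1\oplus\cdots\oplus V_k$, with $\dim V_i\geq 2$, such that the identity
component of $G$ is
\[
G^\circ=G_1\times\cdots\times G_k,
\qquad\text{with } G_i=\SL(V_i)\text{ or }G_i=\Symp(V_i).
\]
\end{thm}

Every group in Theorem~\ref{thm:holonomy} occurs, already for products of compact
manifolds. The cover in Theorem~\ref{thm:singular} is also needed. For example, the
quotient of a projective hyperk\"ahler fourfold by an antisymplectic involution has
trivial canonical class and strongly stable tangent sheaf, but it is neither ICY
nor IHS.

When $D=0$ and $X$ is klt, Theorem~\ref{thm:holonomy} follows from the work of
Greb, Guenancia, and Kebekus on singular Ricci-flat metrics~\cite{ggk}. Before that,
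Druel had used algebraic holonomy to treat canonical singularities in dimension at
most~$5$~\cite{druel}. The metric approach does not carry over to pairs, since
$X\setminus D$ may have no complete Ricci-flat K\"ahler metric at
all~\cite[Prop.~3.4]{guenancia}. Relatedly, $T_X(-\log D)$ need not be
polystable~\cite[Thm.~D]{guenancia}, and we make no claim about such pairs.

Our replacement for Berger's list is Cartan's classification of the irreducible
linear Lie algebras with nonzero first prolongation. It implies that a factor of the
holonomy group other than those in Theorem~\ref{thm:holonomy} would come with a
canonical logarithmic connection. Its torsion and curvature are forced to be
constant, so it develops into a homogeneous space~$M$. A theorem of Cadorel, Deng,
and Yamanoi~\cite{cdy} makes the monodromy finite, and then the developing map is
algebraic. It pulls back the invariant volume form of $M$ to a nonzero logarithmic
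form, which is incompatible with the Hodge filtration of~$M$.

The differential geometry in this outline is classical. The construction of a Lie
algebra from constant torsion and curvature goes back to Cartan and
Nomizu~\cite{nomizu}. Holomorphic connections and $G$-structures have been used to
constrain compact manifolds by Inoue, Kobayashi, and Ochiai~\cite{iko} and by Hwang
and Mok~\cite{hwang-mok}, among others. The application of~\cite{cdy} to the
fundamental groups of Calabi--Yau pairs is taken from~\cite[Prop.~2.9]{guenancia}.

\section{Holonomy bundles and prolongations}

We first describe the holonomy group in a form which is convenient for taking
covers. Let $(X,D)$ be a Calabi--Yau pair. We call a Zariski open set
$X^\circ\subset X$ \defi{good} if its complement has codimension at least~$2$ and
both $X$ and $D$ are smooth on it. Given a good open set, we write
\[
U=X^\circ\setminus D
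\qquad\text{and}\qquad
E=T_{X^\circ}(-\log D).
\]
Sections of $\bigwedge^pE^*$ are the same as reflexive logarithmic $p$-forms on
$(X,D)$. We fix a vector space $V$ of dimension~$n$, and a \defi{frame} of $E$ at
$x$ is an isomorphism $V\to E_x$.

\begin{defn}
A \defi{holonomy bundle} for $(X,D)$ is an algebraic reduction $P\to X^\circ$ of
the frame bundle of $E$, over some good open set, to a reductive subgroup
$G\subset\GL(V)$, such that every regular function on $P$ is constant.
\end{defn}

If $S$ is a finite-dimensional representation of $G$, then sections of the
associated vector bundle $P\times^GS$ are equivariant morphisms $P\to S$. On a
holonomy bundle these are constant, so
\begin{equation}\label{eq:sections}
H^0(X^\circ,P\times^GS)=S^G.
\end{equation}
Conversely, suppose that a reductive reduction satisfies~\eqref{eq:sections} for all
the tensor representations $V^{\otimes a}\otimes (V^*)^{\otimes b}$. Every
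irreducible representation is a summand of one of these, so
\eqref{eq:sections} holds for all~$S$. Decomposing $\cO(P)$ under $G$ then shows
that $\cO(P)=\CC$. A reductive group is determined by its invariant tensors, and so
$G$ is unique up to conjugacy. We can therefore state the existence of the algebraic
holonomy group as follows.

\begin{thm}[Balaji--Koll\'ar~\cite{balaji-kollar}]\label{thm:bk}
If $T_X(-\log D)$ is polystable with respect to an ample class, then $(X,D)$ has a
holonomy bundle, whose structure group is the algebraic holonomy group.
\end{thm}

\noindent In Tannakian terms, the polystable reflexive sheaves of slope zero form a
semisimple tensor category, $G$ is the group of the subcategory generated by
$T_X(-\log D)$, and $P$ is the associated torsor.

\begin{lem}\label{lem:covers}
Let $P\to X^\circ$ be a holonomy bundle with group~$G$. Let
$f\colon Y\to X^\circ$ be a finite surjective morphism from a normal variety, and
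let $P'$ be a connected component of $f^*P$. Then $P'$ is a principal bundle over
$Y$ for a group $G'$ with $G^\circ\subset G'\subset G$, and every regular function
on $P'$ is constant.
\end{lem}

\begin{proof}
The group $G'$ is the stabilizer of the component. The variety $P$ is smooth and
connected, and $P'\to P$ is a finite surjective morphism of normal varieties. Thus,
the characteristic polynomial of a regular function on $P'$ has coefficients in
$\cO(P)=\CC$, and so the function is constant.
\end{proof}

In particular, we can take $Y=P/G^\circ$, which is a connected \'etale cover of
$X^\circ$. The normalization of $X$ in $Y$ is a quasi-\'etale cover with Galois
group $G/G^\circ$, and $P\to Y$ is a holonomy bundle for it with group $G^\circ$. We
call it the \defi{holonomy cover}. By purity of the branch locus, every
quasi-\'etale cover is \'etale over $X^\circ$. Hence Lemma~\ref{lem:covers} also
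shows that its holonomy group lies between $G^\circ$ and~$G$.

Whether a reduction of the frame bundle determines a connection depends on the
following vector space.

\begin{defn}
The \defi{first prolongation} of a Lie algebra $\fg\subset\fgl(V)$ is
\[
\fg^{(1)}=\{A\in\Hom(V,\fg) : A(u)v=A(v)u\text{ for all }u,v\in V\}.
\]
\end{defn}

\begin{ex}\label{ex:orthogonal}
The first prolongation of $\mathfrak{so}(V)$ is zero, which is the linear algebra
behind the uniqueness of the Levi-Civita connection. Structures with this group exist
on open varieties with trivial canonical class. For instance, the Killing form gives
$\SL_2$ an $\SO_3$-structure of constant nonzero curvature. However, when $\SL_2$ is
compactified to a quadric threefold, the volume form has a pole of order~$3$ at
infinity. We will see that a failure of the volume form to be logarithmic is the
obstruction in general.
\end{ex}

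\begin{thm}[Cartan, Kobayashi--Nagano~\cite{kobayashi-nagano}]\label{thm:cartan}
Let $\fg\subset\fgl(V)$ be a complex semisimple Lie algebra which acts
irreducibly. If $\fg^{(1)}\neq 0$, then $\fg$ is $\fsl(V)$, or $\fsp(V)$ for some
symplectic form on~$V$.
\end{thm}

\noindent The full list of irreducible complex Lie algebras with nonzero first
prolongation is also tabulated in~\cite{merkulov-schwachhofer}. Its other entries
are $\fgl(V)$, $\CC\oplus\fsp(V)$, and the isotropy algebras of Hermitian symmetric
spaces, all of which contain the scalars. We need a version for reducible
representations.

\begin{lem}\label{lem:splitting}
Let $\fg\subset\fgl(V)$ be semisimple. Then there are decompositions
\[
V=V_1\oplus\cdots\oplus V_k\oplus W,
\qquad
\fg=\fg_1\oplus\cdots\oplus\fg_k\oplus\fh,
\]
where $\dim V_i\geq 2$, each $\fg_i$ is $\fsl(V_i)$ or $\fsp(V_i)$, and
$\fh\subset\fgl(W)$ is semisimple with $\fh^{(1)}=0$. Each summand of $\fg$ acts
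trivially on the other summands of~$V$.
\end{lem}

\begin{proof}
If $\fg^{(1)}=0$, we take $W=V$. Otherwise, choose a nonzero $A\in\fg^{(1)}$ and a
decomposition $V=V_1\oplus V''$ of representations, with $V_1$ irreducible and
$A(V_1)\neq 0$. For $u\in V_1$ and $v\in V''$, we have
\[
A(u)v=A(v)u\in V''\cap V_1=0.
\]
Thus, $A(V_1)$ is contained in the ideal $\fg_1$ of elements which act trivially on
$V''$. This ideal is therefore nonzero, and it acts faithfully on~$V_1$.

Let $\bar\fg$ be the image of $\fg$ in $\fgl(V_1)$. The restriction of $A$ is a
nonzero element of $\bar\fg^{(1)}$, so $\bar\fg$ is $\fsl(V_1)$ or $\fsp(V_1)$ by
Theorem~\ref{thm:cartan}. Since $\bar\fg$ is simple, $\fg_1$ maps isomorphically
onto it. It follows that $\fg$ is the direct sum of $\fg_1$ and the kernel of
$\fg\to\bar\fg$. That kernel is a semisimple subalgebra of $\fgl(V'')$, and we
conclude by induction on the dimension.
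\end{proof}

\section{Logarithmic forms}

This section contains the global input to the proof. A regular $p$-form on a smooth
quasi-projective variety $Y$ is \defi{logarithmic} if it has at most logarithmic
poles on a compactification with simple normal crossing boundary. The condition does
not depend on the compactification, and it is preserved by pullback. We use the
following two facts from~\cite[2.3.5, 3.2.5, 3.2.13, 3.2.14]{deligne}. First,
logarithmic $p$-forms are closed, and taking cohomology classes identifies them with
$F^pH^p(Y,\CC)$. Second, pullback along a morphism of varieties is strictly
compatible with the Hodge filtration~$F^\bullet$.

\begin{lem}\label{lem:hodge}
Let $M$ be a smooth quasi-projective variety of dimension~$m$ with a nontrivial
algebraic action of the additive group, and let $\mu$ be a regular $m$-form on~$M$.
Let $\phi\colon Y\to M$ be a morphism from a smooth quasi-projective variety. If
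$\phi^*\mu$ is logarithmic, then $\phi^*\mu=0$.
\end{lem}

\begin{proof}
Choose a point where the vector field of the action is nonzero, and a smooth locally
closed hypersurface $Z$ transverse to it there. The action gives a dominant morphism
$\mathbb A^1\times Z\to M$. There is no nonzero logarithmic $m$-form on
$\mathbb A^1\times Z$, because the log canonical bundle of a product
compactification has degree $-1$ on the fibers~$\PP^1$. Hence $M$ has none either,
and $F^mH^m(M,\CC)=0$.

The form $\mu$ has top degree, so it is closed. The class of $\phi^*\mu$ thus lies
both in the image of $\phi^*$ and in $F^mH^m(Y,\CC)$. By strictness, it lies in
$\phi^*F^mH^m(M,\CC)=0$. A logarithmic form with trivial class is zero.
\end{proof}

Now let $(X,D)$ be a Calabi--Yau pair with a good open set $X^\circ$. We fix a
projective log resolution $\pi\colon\widetilde X\to X$ which is an isomorphism over
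$X^\circ$, such that $\widetilde D=\widetilde X\setminus U$ is a simple normal
crossing divisor. This divisor consists of the strict transform of $D$ and all the
exceptional divisors. Since $(X,D)$ is log canonical,
$K_{\widetilde X}+\widetilde D$ is linearly equivalent to an effective exceptional
divisor. In particular, $U$ has logarithmic Kodaira dimension zero. The following
three results therefore apply.

\begin{thm}\label{thm:inputs}
With the notation above:
\begin{enumerate}
\item\label{it:extension} Every section of $\bigwedge^pE^*$ over $X^\circ$ restricts
to a logarithmic form on~$U$.
\item\label{it:psef} Every torsion-free quotient of
$\Omega^1_{\widetilde X}(\log\widetilde D)$ has pseudoeffective determinant.
\item\label{it:nilpotent} Every homomorphism $\pi_1(U)\to\GL_N(\CC)$ has virtually
nilpotent image.
\end{enumerate}
\end{thm}

\noindent Part~\eqref{it:extension} is the extension theorem for log canonical pairs
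of Greb, Kebekus, Kov\'acs, and Peternell~\cite[Thm.~1.5]{gkkp}.
Part~\eqref{it:psef} was proved by Campana and P\u aun~\cite{campana-paun} for all
projective log smooth pairs with pseudoeffective log canonical class.
Part~\eqref{it:nilpotent} was proved by Cadorel, Deng, and Yamanoi~\cite{cdy} for
all smooth quasi-projective varieties which are special in the sense of Campana.
These include the ones of logarithmic Kodaira dimension zero~\cite{campana}.

\begin{prop}\label{prop:semisimple}
Suppose that $(X,D)$ has a holonomy bundle with connected group $G$, and that
$V^G=0$. Then $G$ is semisimple.
\end{prop}

\begin{proof}
Since $G$ is reductive, we also have $(V^*)^G=0$, so $E^*$ has no nonzero section.
Thus, $\widetilde X$ has no nonzero holomorphic $1$-form, and
$\operatorname{Pic}^0(\widetilde X)=0$.

Write $V^*=S_1\oplus\cdots\oplus S_r$ as a sum of irreducible representations. Each
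summand $P\times^GS_i$ of $E^*$ extends to a torsion-free quotient $\cQ_i$ of
$\Omega^1_{\widetilde X}(\log\widetilde D)$. By
Theorem~\ref{thm:inputs}\eqref{it:psef}, the class $c_1(\cQ_i)$ contains a closed
positive current~$T_i$. Let $\beta$ be the pullback to $\widetilde X$ of the
Fubini--Study form under a projective embedding of~$X$. A general linear curve section
of $X$ is contained in $X^\circ$, where $\det E$ is trivial. Hence
\[
\sum_i\int_{\widetilde X}T_i\wedge\beta^{n-1}=0,
\]
and since no term is negative, every term is zero.

The form $\beta$ is strictly positive over $X^\circ$, so $T_i$ vanishes there. By the
support theorem for closed positive currents, $T_i$ is a real combination of
exceptional divisors. The class $c_1(\cQ_i)$ is rational, so it is then also a
rational combination of their classes. Because
$\operatorname{Pic}^0(\widetilde X)=0$, a positive power of $\det\cQ_i$ is trivial
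on $X^\circ$. By~\eqref{eq:sections}, the character $\det S_i$ has finite order.
The connected center of $G$ acts on each $S_i$ by scalars, and so it acts trivially.
\end{proof}

We will twice need to extend a cover of $U$ across the boundary. Given a connected
finite \'etale cover $U'\to U$, let $f\colon X'\to X$ be the normalization of $X$
in~$U'$, and let $D'$ be the reduced preimage of~$D$. We write $X'^\circ$ for the open
subset of $f^{-1}(X^\circ)$ on which $X'$ and $D'$ are smooth. Its complement in
$X'$ has codimension at least~$2$. At a general point of $D'$, the map has the form
$(z_1,\ldots,z_n)\mapsto(z_1^e,z_2,\ldots,z_n)$, and therefore
\begin{equation}\label{eq:log-etale}
f^*E^*\cong\Omega^1_{X'^\circ}(\log D')\qquad\text{on }X'^\circ.
\end{equation}

The next statement is a form of \cite[Prop.~2.9 and Rem.~2.10]{guenancia}. We include
the deduction from Theorem~\ref{thm:inputs}, which is short in our setting.

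\begin{prop}\label{prop:finite}
Under the hypotheses of Proposition~\ref{prop:semisimple}, every homomorphism
$\pi_1(U)\to\GL_N(\CC)$ has finite image.
\end{prop}

\begin{proof}
The image is finitely generated and virtually nilpotent. If it were infinite, then a
subgroup of finite index would surject onto~$\ZZ$. Thus, there would be a connected
finite \'etale cover $U'\to U$ with $H^1(U',\CC)\neq 0$. The Hodge types in this
group are $(1,0)$, $(0,1)$, and $(1,1)$, and the first two are conjugate, so $U'$
would have a nonzero logarithmic $1$-form.

By~\eqref{eq:log-etale} and normality, this form gives a nonzero section of $f^*E^*$
over $f^{-1}(X^\circ)$. On the other hand, $f^*P$ is connected because $G$ is, and so
it has only constant functions by Lemma~\ref{lem:covers}. The space of sections of
$f^*E^*$ is therefore $(V^*)^G=0$, a contradiction.
\end{proof}

\section{Proof of the main theorems}

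Until the end of the proof of Theorem~\ref{thm:connected}, we assume that $(X,D)$ has
a holonomy bundle $P\to X^\circ$ with connected group $G$, and that $V^G=0$. By
Proposition~\ref{prop:semisimple} and Lemma~\ref{lem:splitting}, we can write
\[
V=V'\oplus W
\qquad\text{and}\qquad
G=G'\times H.
\]
Here $G'$ is a product of special linear and symplectic groups acting on
$V'=V_1\oplus\cdots\oplus V_k$, and $H\subset\GL(W)$ is a connected semisimple group
whose Lie algebra satisfies $\fh^{(1)}=0$. Note that $W^H=0$. Our goal is to show
that $W=0$.

Let $Q=P/G'$, which is a principal $H$-bundle, and set
\[
E_W=Q\times^HW
\qquad\text{and}\qquad
\cH=Q\times^H\fh\subset\operatorname{End}(E_W).
\]
We write $\theta\colon E\to E_W$ for the projection. By a \defi{logarithmic
$H$-connection} we mean an algebraic connection $\nabla\colon E_W\to E^*\otimes E_W$
whose matrix, in any local holomorphic section of $Q$, has values in~$\fh$. The sheaf
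$E$ is closed under the Lie bracket, so we can define the torsion of $\nabla$ by
\[
\tau(u,v)=\nabla_u\theta(v)-\nabla_v\theta(u)-\theta([u,v]).
\]
It is a section of $\bigwedge^2E^*\otimes E_W$. The curvature $R$ of $\nabla$ is a
section of $\bigwedge^2E^*\otimes\cH$.

\begin{lem}\label{lem:connection}
There are a logarithmic $H$-connection $\nabla$ on all of $X^\circ$ and an
$H$-equivariant linear map $\kappa\colon\bigwedge^2W\to\fh\oplus W$ such that, in
every frame belonging to $Q$,
\[
R(u,v)+\tau(u,v)=\kappa(\theta(u),\theta(v)).
\]
\end{lem}

\begin{proof}
Over an affine open set the Atiyah sequence of $Q$ splits, so logarithmic
$H$-connections exist there. They form an affine space over the sections of
$E^*\otimes\cH$. Adding such a section changes the torsion through the
$G$-equivariant map
\[
\delta\colon V^*\otimes\fh\to{\textstyle\bigwedge^2}V^*\otimes W,
\qquad
(\delta A)(u,v)=A(u)v_W-A(v)u_W,
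\]
where the subscript denotes the projection to~$W$.

We claim that $\delta$ is injective. Suppose that $\delta A=0$. Taking $u\in V'$ and
$v\in W$ shows that $A$ vanishes on $V'$, since $\fh$ acts faithfully on~$W$. Taking
$u,v\in W$ shows that $A|_W$ belongs to $\fh^{(1)}=0$, which proves the claim.

Choose a $G$-invariant complement $C$ to the image of~$\delta$. Every affine open set
then has exactly one logarithmic $H$-connection whose torsion is a section of
$P\times^GC$. By uniqueness, these glue to a connection $\nabla$ on~$X^\circ$.

Since $R+\tau$ is defined on all of $X^\circ$, equation~\eqref{eq:sections} shows
that it is given by a $G$-equivariant map $\bigwedge^2V\to\fh\oplus W$. We have
\[
{\textstyle\bigwedge^2}V={\textstyle\bigwedge^2}V'\oplus(V'\otimes W)
\oplus{\textstyle\bigwedge^2}W.
\]
The map vanishes on the first summand, because $H$ acts trivially there and has no
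nonzero invariants in $\fh\oplus W$. It vanishes on the second, because $G'$ has no
nonzero invariants there and acts trivially on $\fh\oplus W$. We let $\kappa$ be its
restriction to the third.
\end{proof}

We now integrate this connection. The important point is that the resulting map is
algebraic, so that Hodge theory applies to it.

\begin{lem}\label{lem:developing}
There exist a connected linear algebraic group $K$ containing $H$ as a closed
subgroup, with Lie algebra $\fk=\fh\oplus W$ as a representation of $H$, a connected
finite \'etale cover $f\colon U'\to U$, and a morphism of varieties
\[
\Phi\colon Q\times_{X^\circ}U'\to K
\]
with the following properties. It satisfies $\Phi(qh)=\Phi(q)h$ for $h\in H$, and the
$W$-component of $\Phi^{-1}d\Phi$ is $\theta$, regarded as a $W$-valued $1$-form
on~$Q$.
\end{lem}

\begin{proof}
We begin by constructing $K$. Define an $H$-invariant alternating bracket on
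$\fk=\fh\oplus W$ by keeping the bracket of $\fh$ and setting
\[
[A,w]=Aw,
\qquad
[w,w']=-\kappa(w,w')
\qquad(A\in\fh,\ w,w'\in W).
\]
On $Q|_U$, let $\omega$ be the $\fh$-valued connection form of $\nabla$, and let
$\gamma=\omega+\theta$. The structure equations for the curvature and the torsion are
\begin{align*}
d\omega(u,v)+[\omega(u),\omega(v)]&=R(u,v),\\
d\theta(u,v)+\omega(u)\theta(v)-\omega(v)\theta(u)&=\tau(u,v).
\end{align*}
By Lemma~\ref{lem:connection}, their sum is
\begin{equation}\label{eq:maurer-cartan}
d\gamma(u,v)+[\gamma(u),\gamma(v)]=0.
\end{equation}
The bracket has constant coefficients, so the exterior derivative
of~\eqref{eq:maurer-cartan} says that the Jacobi identity holds for any three values
of $\gamma$ at a point. As $\gamma$ maps each tangent space onto $\fk$, we conclude
that $\fk$ is a Lie algebra.

Since $\fh$ is semisimple and $W^H=0$, we have $[\fh,\fk]=\fk$, and no nonzero
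element of $\fk$ commutes with~$\fh$. Thus, $\fk$ is perfect and
$\ad\colon\fk\to\fgl(\fk)$ is injective. A perfect linear Lie algebra is
algebraic~\cite[Cor.~7.9]{borel}, so there is a connected algebraic group
$K\subset\GL(\fk)$ with Lie algebra $\ad\fk\cong\fk$. The connected group $H$ acts
faithfully on $\fk$, with differential $\ad|_\fh$, and this embeds it as a closed
subgroup of~$K$.

Next, consider the bundle of Lie algebras $\cK=Q\times^H\fk=\cH\oplus E_W$ on
$X^\circ$, with the logarithmic connection
\[
\widetilde\nabla_us=\nabla_us+[\theta(u),s].
\]
If we regard sections over $U$ as equivariant functions $Q\to\fk$, then this
connection is $d+\ad\gamma$. It is flat by~\eqref{eq:maurer-cartan}. By
Proposition~\ref{prop:finite}, its monodromy becomes trivial on a connected finite
\'etale cover $f\colon U'\to U$.

We claim that the flat sections of $f^*\cK$ on $U'$ are algebraic. We use the
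notation of~\eqref{eq:log-etale}. The pulled back connection has logarithmic poles
along $D'$ on $X'^\circ$. If $z$ is a local equation for $D'$, then a flat section
satisfies an equation $z\,\partial s/\partial z=Bs$ with $B$ holomorphic, and so it
grows at most like a power of $1/|z|$. Hence it is meromorphic on $X'^\circ$. Its
coefficients in a rational frame are meromorphic functions on the complement of a
subset of codimension at least~$2$ in the normal projective variety~$X'$. They extend
to $X'$ by Levi's theorem, and so they are rational. A rational section which is
holomorphic on the smooth variety $U'$ is regular, which proves the claim.

Finally, let $Q'=Q\times_{X^\circ}U'$, which is connected, and fix $q_0\in Q'$. For
$\xi\in\fk$, let $s_\xi\colon Q'\to\fk$ be the flat section with $s_\xi(q_0)=\xi$. By
the claim, the formula $\Phi(q)^{-1}\xi=s_\xi(q)$ defines a morphism
$\Phi\colon Q'\to\GL(\fk)$. Equivariance of the $s_\xi$ gives $\Phi(qh)=\Phi(q)h$,
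and flatness gives $\Phi^{-1}d\Phi=\ad\gamma$. Since $\Phi(q_0)=1$ and $\ad\gamma$
has values in the Lie algebra of $K$, the image of $\Phi$ is contained in~$K$.
\end{proof}

\begin{thm}\label{thm:connected}
If a Calabi--Yau pair has a holonomy bundle with connected group $G$, and $V^G=0$,
then $V=V_1\oplus\cdots\oplus V_k$ and $G=G_1\times\cdots\times G_k$, where
$\dim V_i\geq 2$ and each $G_i$ is $\SL(V_i)$ or $\Symp(V_i)$.
\end{thm}

\begin{proof}
With the notation above, suppose that $m=\dim W$ is positive. We apply
Lemma~\ref{lem:developing} and set $M=K/H$, which is a smooth quasi-projective
variety of dimension~$m$. The map $\Phi$ descends to a morphism
$\phi\colon U'\to M$.

Choose a nonzero $\nu\in\bigwedge^mW^*$. It is fixed by the semisimple group $H$, and
so it defines two forms. The first is a $K$-invariant $m$-form $\mu$ on~$M$. The
second is the section
\[
\eta(u_1,\ldots,u_m)=\nu(\theta(u_1),\ldots,\theta(u_m))
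\]
of $\bigwedge^mE^*$ over $X^\circ$, which is nonzero because $\theta$ is surjective.
The pullback of $\mu$ to $K$ is $\nu$ evaluated on the $W$-component of the
Maurer--Cartan form. Lemma~\ref{lem:developing} therefore gives
\[
\phi^*\mu=f^*\eta.
\]
By Theorem~\ref{thm:inputs}\eqref{it:extension}, the right-hand side is a nonzero
logarithmic form on~$U'$.

On the other hand, $H$ is nontrivial, since $W\neq 0$ and $W^H=0$. Being semisimple,
it contains a copy of the additive group. This subgroup acts nontrivially on $M$,
because it acts faithfully on the tangent space $W$ at the base point. We have
contradicted Lemma~\ref{lem:hodge}, and so $W=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holonomy}]
By Theorem~\ref{thm:bk}, the pair has a holonomy bundle, and its holonomy cover has
one with group $G^\circ$. This cover has no nonzero reflexive logarithmic $1$-form,
so $(V^*)^{G^\circ}=0$ by~\eqref{eq:sections}. Thus $V^{G^\circ}=0$, and we apply
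Theorem~\ref{thm:connected} to the holonomy cover.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:singular}]
Let $G$ be the holonomy group. The logarithmic tangent sheaf of the holonomy cover is
stable, hence indecomposable, so $G^\circ$ acts irreducibly on~$V$. As $n\geq 2$, it
has no nonzero invariants, and Theorem~\ref{thm:connected} shows that $G^\circ$ is
$\SL(V)$ or $\Symp(V)$. Moreover, $G\subset\SL(V)$ by~\eqref{eq:sections}, because
$\det E$ is trivial.

If $G^\circ=\SL(V)$, then every quasi-\'etale cover has holonomy group $\SL(V)$. This
group has no nonzero invariants in $\bigwedge^pV^*$ for $0<p<n$, so the pair is ICY.

If $G^\circ=\Symp(V)$, then the algebra of $G^\circ$-invariants in
$\bigwedge^\bullet V^*$ is generated by the symplectic form~$\sigma$. The group $G$
normalizes $G^\circ$, so it acts on $\sigma$ by a character, whose kernel is
$G^\circ$. Since $G$ fixes $\sigma^{n/2}$, the quotient $G/G^\circ$ is cyclic of
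order dividing $n/2$. The holonomy cover and all of its quasi-\'etale covers have
holonomy group $\Symp(V)$. By~\eqref{eq:sections}, the algebra of reflexive
logarithmic forms on each of them is generated by the nondegenerate $2$-form
corresponding to~$\sigma$. This form is closed by
Theorem~\ref{thm:inputs}\eqref{it:extension}. Hence the holonomy cover is IHS.
\end{proof}

To deduce Theorem~\ref{thm:main}, it remains to check that $X$ is projective and
simply connected. We argue as Guenancia does for ICY and IHS
pairs~\cite[Thm.~A]{guenancia}, using only stability.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A nonzero holomorphic $2$-form $\sigma$ on $X$ would give a nonzero map
$T_X(-\log D)\to\Omega^1_X(\log D)$ between stable bundles of slope zero, which must
be an isomorphism. Then $n$ would be even and $\sigma^{n/2}$ would be a nowhere
vanishing section of $K_X+D$. This is impossible, because a holomorphic $n$-form
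vanishes along $D\neq 0$ when regarded as a section of $K_X+D$. Thus
$h^{2,0}(X)=0$, and $X$ is projective by Kodaira's criterion.

Let $\cQ$ be a torsion-free quotient of $\Omega^1_X(\log D)$ of rank strictly between
$0$ and~$n$. Its first Chern class is pseudoeffective by~\cite{campana-paun}, and it
is nonzero by stability. It therefore has positive degree with respect to every
K\"ahler class. Hence $T_X(-\log D)$ is also stable with respect to any ample class.

Since $K_X\sim-D$ has negative degree, $X$ is uniruled~\cite{miyaoka-mori}, and so the
base $Z$ of its maximal rationally connected fibration has dimension less than~$n$. We
take $Z$ to be smooth and projective. If $\dim Z>0$, then $Z$ is not
uniruled~\cite{ghs}, and $K_Z$ is pseudoeffective~\cite{bdpp}. The pullback of
$\Omega^1_Z$ then gives a subsheaf of $\Omega^1_X(\log D)$ of rank $\dim Z$ and
nonnegative degree, contrary to stability. Therefore, $X$ is rationally connected,
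and so it is simply connected~\cite[Cor.~4.18]{debarre}.

By purity of the branch locus, $(X,D)$ has no nontrivial quasi-\'etale cover. Thus,
$T_X(-\log D)$ is strongly stable, and Theorem~\ref{thm:singular} shows that $(X,D)$
itself is ICY or IHS.
\end{proof}

\end{document}
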